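# Every 370k-strong digraph has a k-strong orientation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jackson and Thomassen conjectured in 1989 that every $2k$-strong digraph contains a spanning $k$-strong oriented subdigraph. For general digraphs it was not known whether any connectivity suffices, even for $k=2$. We prove the conjecture up to a constant factor: connectivity $185(2k-1)$ suffices for every digraph. In particular, every $370k$-connected graph has a $k$-strong orientation. The best previous bounds for graphs were quadratic in $k$.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs. A *digon* is a pair of opposite arcs $uv,vu$. An arc is *single* if it lies in no digon, and a digraph is *oriented* if all its arcs are single. A digraph is *$k$-strong* if it has more than $k$ vertices and remains strongly connected after any set of fewer than $k$ vertices is deleted.

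An *orientation* of a digraph is obtained by deleting one arc from each digon. Having a $k$-strong orientation is equivalent to having a spanning $k$-strong oriented subdigraph.

Let $f(k)$ be the least $K$ such that every $K$-strong digraph has a $k$-strong orientation, with $f(k)=\infty$ if there is no such $K$. The complete digraph on $2k$ vertices shows that $f(k)\ge 2k$. Jackson and Thomassen [14] conjectured that $f(k)=2k$. This holds for $k=1$ by a theorem of Boesch and Tindell [5]. The weaker conjecture that $f(k)$ is finite is recorded as open, already for $k=2$, in [3, 16, 17].

### Previous results

For $k\ge2$, bounds were known only for special classes.

* **Generalizations of tournaments.** Connectivity $3k-2$ suffices for locally semicomplete digraphs (Guo [10]) and for quasi-transitive digraphs (see [2]). Zhou, Bang-Jensen, Zhou and Yan [17] proved that $4k+1$ suffices for extended semicomplete digraphs and for semicomplete compositions with at least three parts. They also proved that $5k$ suffices for semicomplete split digraphs.
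* **Split digraphs.** Zhou, Bang-Jensen and Yan [16] proved that every $k$-strong split digraph with minimum semidegree at least $26k+15$ has a $k$-strong orientation.
* **Dense digraphs.** Bang-Jensen and Wei [3] proved that minimum semidegree $\lfloor (n+k-1)/2\rfloor$ suffices when the order $n$ is large in terms of $k$.
* **Symmetric digraphs, that is, undirected graphs.** Thomassen [15] proved that connectivity $4$ suffices for $k=2$. Garamvölgyi, Jordán, Király and Villányi [9] used rigidity theory to prove that $320k^2$ suffices for all $k$. Bai, Bang-Jensen and Yan [1] improved this to $(25k^2+41k-16)/2$ for $k\ge3$, and to $8k^2+212k+1404$ for large $k$.

### New results

We prove a linear bound with no structural hypothesis.

**Theorem 1.** *For every $k\ge1$, every $185(2k-1)$-strong digraph contains a spanning $k$-strong oriented subdigraph. Thus $2k\le f(k)<370k$.*

This proves the finiteness conjecture stated in [17] and determines the order of growth of $f$. Replacing each edge of a graph by a digon gives the following.

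**Corollary 2.** *Every $185(2k-1)$-connected graph has a $k$-strong orientation.*

Corollary 2 improves the bounds of [1] for every $k\ge 28$. We have not optimized the constant. On the special classes of [10, 16, 17], the constants in those papers remain smaller than ours, and the exact conjecture $f(k)=2k$ remains open.

### Method

As in [9], we join two one-sided structures through a small common set of roots. In one structure every vertex is robustly reachable from the roots. In the other, every vertex robustly reaches the roots. The proof has three steps.

1. We pass to a subdigraph that retains both one-sided properties and has many single arcs entering and leaving every vertex (Section 4). This uses a variant of a rounding theorem of Fukunaga, Nutov and Ravi [8].
2. We choose the two structures so that no arc of one is opposite to an arc of the other, still allowing digons inside each (Section 5). This is the main step. It is modelled on Lovász's proof [12] of Edmonds' branching theorem, with a new counting lemma to handle vertex separators.
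3. We remove the digons inside each structure separately (Section 3). The single arcs let us reduce to vertex-disjoint digons, which we orient by submodular flows, following Frank [7].

Beyond elementary facts, the only result used without proof is the Edmonds–Giles theorem, stated in Section 3.

## 2. Demands, tight sets and critical arcs

In Sections 2–5 all digraphs have the same vertex set $V$, and we identify a digraph with its arc set. Write $F^{-1}=\{vu:uv\in F\}$. For $X\subseteq V$ let
$$N_H^+[X]=X\cup\{u: vu\in H\text{ for some }v\in X\},\qquad N_H^+(X)=N_H^+[X]\setminus X.$$
Define $N^-_H[X]$ and $N^-_H(X)$ in the same way using in-neighbours. For any nonnegative vertex weights $w$, the functions
$$X\mapsto w(N_H^\pm(X))=w(N_H^\pm[X])-w(X)$$
are submodular.

A *demand* is a function $p:2^V\to\mathbb Z$ that is nonincreasing under inclusion and supermodular, that is,
$$p(X)+p(X')\le p(X\cap X')+p(X\cup X')\quad\text{for all }X,X'\subseteq V.$$
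Demands may take negative values. Multiplying a demand by a positive integer, or adding an integer constant, gives another demand.

We say that $H$ *out-covers* a set function $p$ if $|N^+_H(X)|\ge p(X)$ for every **nonempty** $X\subseteq V$. It *in-covers* $p$ if the same holds with $N_H^-$. Every statement below has a dual, obtained by reversing all arcs.

For the rest of this section, let $H$ out-cover a demand $p$, and write $N=N_H^+$. A nonempty set $X$ is *tight* if $|N(X)|=p(X)$.

**Lemma 3.** *If two tight sets $X,X'$ intersect, then $X\cap X'$ and $X\cup X'$ are tight, and $N[X\cap X']=N[X]\cap N[X']$.*

*Proof.* Put $\sigma(X)=|N[X]|-|X|-p(X)$. We have $N[X\cup X']=N[X]\cup N[X']$ and $N[X\cap X']\subseteq N[X]\cap N[X']$. Hence
$$0\le\sigma(X\cap X')+\sigma(X\cup X')\le \sigma(X)+\sigma(X')-\bigl|(N[X]\cap N[X'])\setminus N[X\cap X']\bigr|.$$
Since $\sigma(X)=\sigma(X')=0$, all assertions follow. ∎

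An arc $vu\in H$ is *critical* if $H-vu$ does not out-cover $p$. Equivalently, it has a *witness*: a tight set $X$ with
$$v\in X\quad\text{and}\quad u\notin N[X-v].$$
In particular, a witness does not contain $u$. A tight subset of a witness that contains $v$ is again a witness. So, by Lemma 3, if some critical arc leaves $v$, there is a unique smallest tight set containing $v$, and it is a witness for every critical arc leaving $v$.

The next lemma is in the spirit of Mader's work on minimally $k$-strong digraphs [13].

**Lemma 4.** *Let $H$ out-cover a demand $p\le T$, where $T\ge1$.*

(a) *Some subdigraph of $H$ with maximum out-degree at most $T$ out-covers $p$.*

(b) *If $A\subseteq H$ has minimum out-degree at least $T$, then there is $B\subseteq H\setminus A$ with maximum out-degree at most $1$ such that $A\cup B$ out-covers $p$.*

*Proof.* Suppose that, in some digraph out-covering $p$, two critical arcs $vu_1,vu_2$ leave $v$. Let $X$ be the smallest tight set containing $v$. Then
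$$N(X-v)\subseteq (N(X)\setminus\{u_1,u_2\})\cup\{v\},$$
so $|N(X-v)|<p(X)\le p(X-v)$. Therefore $X-v$ is empty, and $v$ has out-degree $p(\{v\})\le T$.

For (a), take a minimal subdigraph out-covering $p$. All its arcs are critical, so every out-degree is at most $\max\{1,T\}=T$.

For (b), take a minimal $B$ such that $A\cup B$ out-covers $p$. All arcs of $B$ are critical in $A\cup B$. If two of them left $v$, then $v$ would have out-degree at least $T+2$, contradicting the first paragraph. ∎

## 3. Removing digons from a one-sided cover

For a digraph $M$, let $\delta_M^+(X)$ and $\delta_M^-(X)$ be the sets of arcs leaving and entering $X$. We use the following special case of the Edmonds–Giles theorem on submodular flows over crossing families.

**Theorem (Edmonds and Giles [6]).** *Let $M$ be a digraph on $V$, and let $b:2^V\to\mathbb Z$ be submodular. If the system*
$$x\in[0,1]^M,\qquad x(\delta_M^+(X))-x(\delta_M^-(X))\le b(X)\quad(\emptyset\ne X\subseteq V)$$
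*has a solution, then it has an integral solution.*

**Lemma 5.** *Let $p$ be a demand with $4p\le T$, where $T\ge1$. Suppose that $H$ out-covers $4p$ and that at least $T$ single arcs of $H$ leave every vertex. Then some oriented subdigraph of $H$ out-covers $p$.*

*Proof.* Let $A$ be the set of single arcs of $H$. By Lemma 4(b), some $H'=A\cup B\subseteq H$ out-covers $4p$, where $B$ has maximum out-degree at most $1$. Both arcs of any digon of $H'$ lie in $B$. Hence the digons of $H'$ are pairwise vertex-disjoint.

Let $A'$ be the set of single arcs of $H'$, and let $M$ consist of one arc from each digon of $H'$. The function
$$h(X)=2p(X)-|N^+_{A'}(X)|$$
is supermodular. For nonempty $X$,
$$|\delta_M^+(X)|+|\delta_M^-(X)|\ \ge\ 4p(X)-|N^+_{A'}(X)|\ \ge\ 2h(X).$$
So $x\equiv\frac12$ solves the Edmonds–Giles system for the submodular function $b(X)=|\delta^+_M(X)|-h(X)$.

Take an integral solution, and reverse the arcs of $M$ on which it equals $1$. The resulting digraph $M'$ satisfies $|\delta^+_{M'}(X)|\ge h(X)$ for all nonempty $X$.

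The digraph $G=A'\cup M'\subseteq H$ is oriented. The arcs of $M'$ have distinct heads, so for nonempty $X$,
$$2|N_G^+(X)|\ge |N^+_{A'}(X)|+|\delta^+_{M'}(X)|\ge 2p(X).\qquad∎$$

## 4. Creating many single arcs

The next lemma is a variant of the theorem of Fukunaga, Nutov and Ravi [8] on degree-bounded out-connected subgraphs. We include a full proof. It uses iterative rounding [11] and a fractional token count as in [4].

**Lemma 6.** *Let $p\le T$ be a demand, where $T$ is a positive integer. Let $\lambda\ge1$ be real, and let $D$ in-cover $\lambda p$. For each vertex $v$, let $E_v$ be a set of at most $\Delta$ arcs of $D$ leaving $v$. Then some $H\subseteq D$ in-covers $p$, has maximum in-degree at most $T$, and satisfies*
$$|H\cap E_v|\le 2\Delta/\lambda+2T+3\qquad\text{for all }v\in V.$$

*Proof.* The in-degree bound can be imposed at the end by the dual of Lemma 4(a), so we ignore it.

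A *biset* is a pair $U=(U^{\rm i},U^{\rm o})$ with $\emptyset\ne U^{\rm i}\subseteq U^{\rm o}\subseteq V$. We call $U^{\rm i}$ its *inner set*. An arc $uv$ *enters* $U$ if $v\in U^{\rm i}$ and $u\notin U^{\rm o}$. Let $\delta_F(U)$ be the set of arcs of $F$ entering $U$, and put
$$g(U)=p(U^{\rm i})-|U^{\rm o}\setminus U^{\rm i}|.$$
If $|\delta_H(U)|\ge g(U)$ for every biset $U$, then $H$ in-covers $p$, as we see by taking $U=(X,N^-_H[X])$.

**The procedure.** We maintain disjoint sets $J\subseteq D$ of chosen arcs and $E\subseteq\bigcup_vE_v$ of undecided arcs. Let $C$ be the current set of tails of arcs in $E$. We keep the following system in $x\in[0,1]^E$ feasible:
$$x(\delta_E(U))\ge g(U)-|\delta_J(U)|\quad\text{for every biset }U,\tag{1}$$
$$x(E\cap E_v)\le \Delta/\lambda-|J\cap E_v|/2\quad\text{for every }v\in C.\tag{2}$$

Initially $E=\bigcup_vE_v$ and $J=D\setminus E$. Then $x\equiv1/\lambda$ is feasible, because
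$$|\delta_D(U)|\ge\lambda p(U^{\rm i})-|U^{\rm o}\setminus U^{\rm i}|\ge\lambda g(U).$$

While $E\neq\emptyset$, take an extreme point $x$ of the system and perform one of these steps.

* If $x_a=0$ for some $a\in E$, discard $a$.
* If $x_a\ge\frac12$ for some $a\in E$, move $a$ to $J$.
* If $|E\cap E_v|\le 2T+3$ for some $v\in C$, move all of $E\cap E_v$ to $J$.

Each step preserves feasibility and shrinks $E$. By (2), the first two steps keep $|J\cap E_v|\le2\Delta/\lambda$. The third is applied at most once for each $v$, and $J\cap E_v$ does not change afterwards. So when $E$ becomes empty, $H=J$ is as required.

It remains to show that some step always applies. Suppose not. Then $0<x_a<\frac12$ for all $a\in E$, and
$$|E|>(2T+3)|C|.\tag{3}$$

**Uncrossing.** Call a biset *active* if it satisfies (1) with equality. Let $\chi(U)\in\mathbb R^E$ be the incidence vector of $\delta_E(U)$. Order bisets by coordinatewise inclusion. A family of bisets is *laminar* if any two members whose inner sets intersect are comparable.

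Suppose the inner sets of $U$ and $U'$ intersect. Let $U\wedge U'$ and $U\vee U'$ be their coordinatewise intersection and union. Every arc enters at least as many of $U,U'$ as of $U\wedge U',U\vee U'$. Also
$$g(U)+g(U')\le g(U\wedge U')+g(U\vee U').$$
Since $x>0$, it follows that if $U,U'$ are active, then so are $U\wedge U'$ and $U\vee U'$, and
$$\chi(U)+\chi(U')=\chi(U\wedge U')+\chi(U\vee U').$$

Let $z=\sum y_U\chi(U)$ be a nonnegative combination over active bisets. Among all such representations of $z$ with the same value of $\sum y_U$, choose one maximizing $\sum y_U(|U^{\rm i}|+|U^{\rm o}|)^2$. Its support is laminar. Otherwise, moving weight from two incomparable members with intersecting inner sets to their intersection and union would increase this sum.

So the cone generated by the vectors of active bisets is covered by finitely many subspaces, each spanned by a laminar family of active bisets. The cone has nonempty interior in its own span, so one of these subspaces is the whole span.

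Hence there is a laminar family $\mathcal L$ of active bisets whose vectors form a basis of that span. As $x$ is an extreme point with no coordinate equal to $0$ or $1$,
$$|E|\le|\mathcal L|+|C|.\tag{4}$$

**First count.** View $\mathcal L$ as a rooted forest under inclusion. An arc of $E$ *starts* at $U\in\mathcal L$ if it enters $U$ but no child of $U$. It *stops* at $U$ if it enters a child of $U$ but not $U$.

The members whose inner set contains a given vertex $v$ form a chain, and those entered by an arc $uv$ form an initial segment of this chain. So each arc starts at most once and stops at most once. Put
$$\tau(U)=\sum_{a\text{ starts at }U}(1-x_a)+\sum_{a\text{ stops at }U}x_a .$$
Then $\sum_{U\in\mathcal L}\tau(U)\le|E|$.

The children of $U$ have disjoint inner sets. Thus the vector
$$\chi(U)-\sum_{U'\text{ a child of }U}\chi(U')$$
equals $1$ on arcs starting at $U$, equals $-1$ on arcs stopping at $U$, and vanishes elsewhere. It is nonzero by linear independence. Its scalar product with $x$ is an integer, because all members of $\mathcal L$ are active. Therefore $\tau(U)$ is a positive integer.

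If no arc stops at $U$, that scalar product is a positive integer. Since $1-x_a>x_a$, we then have $\tau(U)\ge2$. Let $\ell$ be the number of members at which no arc stops. We obtain $|\mathcal L|+\ell\le|E|$, so $\ell\le|C|$ by (4). In particular, the forest has at most $|C|$ leaves.

**Second count.** Partition the forest into maximal paths $U_0<U_1<\dots<U_r$ in which $U_{j-1}$ is the only child of $U_j$ for each $j\ge1$. The bottom member $U_0$ of such a path is a leaf or has at least two children. So there are at most $2|C|$ paths.

If an arc with tail $u$ stops at $U_j$, where $j\ge1$, then $u\in C\cap(U_j^{\rm o}\setminus U_{j-1}^{\rm o})$. Hence the number of indices $j\ge1$ such that some arc stops at $U_j$ is at most
$$|C\cap(U_r^{\rm i}\setminus U_0^{\rm i})|+|U_r^{\rm o}\setminus U_r^{\rm i}|.$$
The second term is at most $T-1$. Indeed, $U_r$ is active and $\chi(U_r)\ne0$, so $g(U_r)\ge1$.

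The sets $U_r^{\rm i}\setminus U_0^{\rm i}$ of different paths are disjoint. This is because two paths either have incomparable tops, or the top of one lies below the bottom of the other.

Count the bottom members, then the members at which no arc stops, and then all remaining members. This gives
$$|\mathcal L|\le 2|C|+|C|+\bigl(|C|+2|C|(T-1)\bigr)=(2T+2)|C|.$$
Together with (4), this contradicts (3). ∎

**Lemma 7.** *Let $T,\Delta$ be positive integers and let $\lambda\ge1$ satisfy*
$$\Delta-2\Delta/\lambda\ge5T+3.$$
*Let $p,q\le T$ be demands. Suppose that $D$ in-covers $\lambda p$, out-covers $\lambda q$, and has all in-degrees and out-degrees at least $\Delta$. Then some $D'\subseteq D$ in-covers $p$, out-covers $q$, and has at least $T$ single arcs entering and at least $T$ single arcs leaving every vertex.*

*Proof.* For each $v$, choose a set $I_v$ of $\Delta$ arcs of $D$ entering $v$ and a set $O_v$ of $\Delta$ arcs of $D$ leaving $v$.

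Lemma 6 with $E_v=D\cap I_v^{-1}$ gives $H_1$ in-covering $p$. Its dual with $E_v=D\cap O_v^{-1}$ gives $H_2$ out-covering $q$. Put $H=H_1\cup H_2$. Since $H_2$ has maximum out-degree at most $T$,
$$|H\cap I_v^{-1}|\le(2\Delta/\lambda+2T+3)+T\le\Delta-2T.$$
Symmetrically, $|H\cap O_v^{-1}|\le\Delta-2T$.

Let $\Gamma$ be the undirected graph whose edges are the digons of $D$ with neither arc in $H$. Using Euler tours, orient $\Gamma$ so that the in-degree and out-degree of each vertex differ by at most $1$. Let $D'$ consist of $H$, the single arcs of $D$, and this orientation of $\Gamma$. Since $H\subseteq D'$, both covering properties hold.

Fix $v$, and take $2T$ arcs of $I_v$ whose reverses are not in $H$. Suppose $s$ of them belong to digons that are edges of $\Gamma$. The other $2T-s$ are single arcs of $D'$. The orientation of $\Gamma$ supplies at least $\lfloor s/2\rfloor$ further single arcs entering $v$. As $s\le 2T$, the total is at least $T$. The argument for arcs leaving $v$ is symmetric. ∎

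## 5. Separating the two directions

We begin with the counting lemma. Its bound depends only on the size of the separator $S$, and not on the demand.

**Lemma 8.** *Let $H$ out-cover a demand $q$, and let $V$ be the disjoint union of $Y$, $S$ and $W$. Suppose that*

(i) *no tight set is contained in $Y\cup S$, and*

(ii) *whenever $uv\in H$ with $u\in W$ and $v\in Y$, the reverse $vu$ is a critical arc of $H$.*

*Then at most $|S|$ critical arcs of $H$ go from $Y$ to $W$.*

*Proof.* Write $N=N_H^+$, and let $C$ be the set of critical arcs from $Y$ to $W$. We first construct tight sets $X_1,\dots,X_r$ with the following properties, where $Z_i=X_1\cup\dots\cup X_i$ and $Z_0=\emptyset$.

(a) If $j<i$, then $X_j\subseteq X_i$ or $X_j\cap X_i=\emptyset$.

(b) $X_i$ is a witness for every arc of $C$ whose tail lies in $X_i\setminus Z_{i-1}$.

(c) $Z_r$ contains the tails of all arcs of $C$.

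Suppose $X_1,\dots,X_{i-1}$ have been chosen. Call a vertex *new* if it is the tail of an arc of $C$ and lies outside $Z_{i-1}$. If no vertex is new, stop.

Otherwise, let $X$ be inclusion-minimal among tight sets containing a new vertex. Let $X_i$ be the union of $X$ and those inclusion-maximal members of $\{X_1,\dots,X_{i-1}\}$ that meet $X$. Then $X_i$ is tight by Lemma 3, and (a) holds.

To check (b), let $vu\in C$ with $v\in X_i\setminus Z_{i-1}=X\setminus Z_{i-1}$. By minimality, $X$ is the smallest tight set containing $v$. So $u\notin N[X-v]$. If $j<i$ and $X_j$ meets $X$, then $v\notin X_j$, and Lemma 3 gives
$$N[X]\cap N[X_j]=N[X\cap X_j]\subseteq N[X-v].$$
As $u\in N[X]$, it follows that $u\notin N[X_j]$. Hence $u\notin N[X_i-v]$, which proves (b). The number of new vertices decreases at each step, so the construction ends, and then (c) holds.

Now put
$$Q_i=X_i\setminus(Z_{i-1}\cup W),\qquad \Pi_i=N[X_i]\setminus N[X_i\setminus Q_i].$$
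The sets $Q_i$ partition $Z_r\cap(Y\cup S)$. By (i), the set $X_i\setminus Q_i\supseteq X_i\cap W$ is nonempty. Therefore
$$|N(X_i\setminus Q_i)|\ge q(X_i\setminus Q_i)\ge q(X_i)=|N(X_i)|.$$
In terms of closed neighbourhoods, this says
$$|\Pi_i|\le|Q_i|.\tag{5}$$

Every arc $vu\in C$ has its tail in some $Q_i$, and then $u\in\Pi_i\cap W$ by (b). Also by (b), distinct arcs of $C$ with tails in the same $Q_i$ have distinct heads. Thus
$$\sum_i|\Pi_i\cap W|\ge|C|.\tag{6}$$

Next let $y\in Z_r\cap Y$, say $y\in Q_i$. Then $y$ has no in-neighbour $u\in X_i\cap W$. Indeed, (ii) would give $yu\in C$, and (b) would then give $u\notin X_i$.

Choose the least $l$ such that $X_l\subseteq X_i$ and $y\in N[Q_l]$. Such an index exists, since $l=i$ qualifies. Consider any $z\in X_l\setminus Q_l$.

* If $z\in W$, then $y\notin N[\{z\}]$ by the previous paragraph.
* Otherwise $z\in Q_j$ for some $j<l$. Then $X_j\subseteq X_l\subseteq X_i$ by (a), so $y\notin N[\{z\}]$ by the choice of $l$.

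Hence $y\in\Pi_l$. This proves
$$\sum_i|\Pi_i\cap Y|\ge|Z_r\cap Y|.\tag{7}$$

Combining (5), (6) and (7), we get
$$|C|+|Z_r\cap Y|\le\sum_i|Q_i|=|Z_r\cap Y|+|Z_r\cap S|.$$
So $|C|\le|S|$. ∎

**Lemma 9.** *Let $p,q$ be demands with $p\le t$, where $t$ is a positive integer. Let $D$ in-cover $2p$, and let $A$ be the set of single arcs of $D$. Suppose that $B\subseteq D\setminus A$ has maximum out-degree at most $1$ and that $A\cup B$ out-covers $q$. Then there are $H_1,H_2\subseteq D$, both containing $A$, such that*

* *$H_1$ in-covers $p/2$;*
* *$H_2$ out-covers $q-t$;*
* *no arc of $H_1$ is the reverse of an arc of $H_2$.*

*Proof.* For $F\subseteq B$, define
$$H_1=D\setminus(B\setminus F)^{-1},\qquad H_2=A\cup(B\setminus F).$$
For every choice of $F$, both digraphs contain $A$ and the third conclusion holds. Adding an arc $vu$ to $F$ deletes $vu$ from $H_2$ and adds $uv$ to $H_1$.

Give a vertex $v$ weight $w(v)=2$ if it is the tail of an arc of $F$, and weight $w(v)=1$ otherwise. Put
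$$\varphi(Y)=p(Y)-w(N^-_{H_1}(Y)).$$
This function is integer-valued and supermodular. None of its values increases when $F$ grows.

We show by induction on $j=0,\dots,t$ that $F$ can be chosen so that
$$\varphi(Y)\le t-j\ \text{ for all nonempty }Y,\qquad\text{and}\qquad H_2\text{ out-covers }q-j.\tag{8}$$
For $j=0$, take $F=\emptyset$. The case $j=t$ proves the lemma, because $w\le2$.

Suppose (8) holds for some $j<t$. We enlarge $F$ one arc at a time. Call a nonempty set $Y$ *deficient* if currently $\varphi(Y)=t-j$. By supermodularity, the union of two intersecting deficient sets is deficient.

From now on, "tight" and "critical" refer to the current $H_2$ and the demand $q-j-1$. We maintain two invariants.

**(I1)** $H_2$ out-covers $q-j-1$.

**(I2)** For every deficient $Y$, no tight set is contained in $N^-_{H_1}[Y]$.

Both hold at the start, since by (8) there are then no tight sets. Once no deficient set remains, (8) holds for $j+1$. As $B$ is finite, it suffices to show that whenever a deficient set exists, we can add an arc to $F$ and preserve both invariants.

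**Finding the arc.** Let $Y$ be an inclusion-maximal deficient set. Put
$$S=N^-_{H_1}(Y),\qquad W=V\setminus(Y\cup S).$$
We have $|S|\le w(S)=p(Y)-(t-j)<p(Y)$. Hence
$$|N^-_D(Y)|\ge2p(Y)>2|S|,$$
so more than $|S|$ arcs of $D$ go from $W$ to $Y$. None of these arcs is in $H_1$. Therefore all their reverses lie in $B\setminus F\subseteq H_2$.

Suppose all these reverses were critical. Then Lemma 8 would apply to $H_2$: hypothesis (i) follows from (I2), and hypothesis (ii) holds because $H_2\subseteq D$. But there would be more than $|S|$ critical arcs from $Y$ to $W$, a contradiction.

So some arc $vu\in B\setminus F$ with $v\in Y$ and $u\in W$ is not critical. Add it to $F$. This preserves (I1). It also raises $w(v)$ from $1$ to $2$, since $vu$ is the only arc of $B$ leaving $v$.

**Checking (I2).** Let $Y'$ be deficient after this step. Then $Y'$ was deficient before it. Moreover, neither the set $N^-_{H_1}(Y')$ nor the weight of any of its vertices has changed. In particular, $v\notin N^-_{H_1}(Y')$.

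Suppose $v\in Y'$. Then $Y\cup Y'$ was deficient before the step, so $Y'\subseteq Y$ by maximality. Thus, before the step, $N^-_{H_1}[Y']\subseteq Y\cup S$. The new arc $uv$ therefore adds $u$ to $N^-_{H_1}(Y')$, a contradiction.

Hence $v\notin N^-_{H_1}[Y']$. Deleting $vu$ from $H_2$ does not change the out-neighbourhood of any subset of $N^-_{H_1}[Y']$. No such subset was tight before the step, so none is tight afterwards. This proves (I2) and completes the induction. ∎

## 6. Proof of Theorem 1

Put $m=2k-1$, and let $D_0$ be a $185m$-strong digraph.

**Roots and demands.** Choose any set $R=\{r_1,\dots,r_m\}$ of $m$ vertices. Let $V=V(D_0)\setminus R$ and $D=D_0[V]$. Then $D$ is $184m$-strong, so all its in-degrees and out-degrees are at least $184m$.

Each $r_i$ has at least $184m$ out-neighbours and at least $184m$ in-neighbours in $V$. For each $i$, choose a set $P_i^+\subseteq V$ of out-neighbours of $r_i$ and a set $P_i^-\subseteq V$ of in-neighbours of $r_i$ with
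$$|P_i^+|=|P_i^-|=92m,\qquad P_i^+\cap P_i^-=\emptyset.$$
Sets with different indices may overlap. For $X\subseteq V$, define
$$\alpha(X)=|\{i:P_i^+\cap X=\emptyset\}|,\qquad \beta(X)=|\{i:P_i^-\cap X=\emptyset\}|.$$
For a fixed set $P$, the indicator of $P\cap X=\emptyset$ is nonincreasing and supermodular in $X$. So $\alpha$ and $\beta$ are demands, with values between $0$ and $m$.

We claim that $D$ in-covers $92\alpha$. Let $X$ be nonempty with $\alpha(X)>0$.

* If $N_D^-[X]\ne V$, then deleting $N^-_D(X)$ destroys the strong connectivity of $D$. So $|N^-_D(X)|\ge184m$.
* If $N^-_D[X]=V$, then $N^-_D(X)=V\setminus X$ contains some $P_i^+$. So $|N^-_D(X)|\ge92m$.

In both cases $|N^-_D(X)|\ge92\alpha(X)$, as claimed. Symmetrically, $D$ out-covers $92\beta$.

**Step 1: single arcs.** Apply Lemma 7 with
$$p=20\alpha,\quad q=20\beta,\quad T=20m,\quad\lambda=92/20,\quad\Delta=184m.$$
Its numerical hypothesis holds, since
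$$\Delta-2\Delta/\lambda=104m\ge100m+3=5T+3.$$
We obtain $D'\subseteq D$ that in-covers $20\alpha$ and out-covers $20\beta$. The set $A$ of single arcs of $D'$ has minimum in-degree and minimum out-degree at least $20m$.

**Step 2: separation.** By Lemma 4(b), there is $B\subseteq D'\setminus A$ with maximum out-degree at most $1$ such that $A\cup B$ out-covers $20\beta$. Also, $D'$ in-covers $16\alpha$. Apply Lemma 9 to $D'$ with
$$p=8\alpha,\quad q=20\beta,\quad t=8m.$$
We obtain $H_1,H_2\subseteq D'$, both containing $A$, such that
$$H_1\text{ in-covers }4\alpha,\qquad H_2\text{ out-covers }20\beta-8m=4(5\beta-2m),$$
and no arc of $H_1$ is the reverse of an arc of $H_2$.

**Step 3: orientation.** The arcs of $A$ are single in both $H_1$ and $H_2$. So Lemma 5 and its dual apply with $T=20m$. They give oriented digraphs $G_1\subseteq H_1$ and $G_2\subseteq H_2$ such that, for every nonempty $X\subseteq V$,
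$$|N^-_{G_1}(X)|\ge\alpha(X),\qquad |N^+_{G_2}(X)|\ge5\beta(X)-2m.\tag{9}$$
By Step 2, the union $G_1\cup G_2$ is oriented.

Let $G$ be the spanning subdigraph of $D_0$ consisting of $G_1\cup G_2$ together with, for each $i$, all arcs from $P_i^-$ to $r_i$ and all arcs from $r_i$ to $P_i^+$. Since $P_i^+\cap P_i^-=\emptyset$, the digraph $G$ is oriented.

**$G$ is $k$-strong.** Clearly $G$ has more than $k$ vertices. Let $S\subseteq V(D_0)$ with $|S|\le k-1$, and put $s=|S\cap V|$.

Let $u,v\in V\setminus S$. Let $X$ be the set of vertices reachable from $u$ in $G_2-S$, and let $Y$ be the set of vertices from which $v$ is reachable in $G_1-S$. Both $N^+_{G_2}(X)$ and $N^-_{G_1}(Y)$ are contained in $S\cap V$. By (9),
$$\alpha(Y)\le s,\qquad\beta(X)\le\frac{2m+s}{5}.$$

Call an index $i$ *bad* if $r_i\in S$, or $P_i^+\cap Y=\emptyset$, or $P_i^-\cap X=\emptyset$. The number of bad indices is at most
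$$(|S|-s)+s+\frac{2m+s}{5}\le\frac{2m+6(k-1)}5=m-\frac35<m.$$
So some index $i$ is not bad. In $G-S$ we can walk from $u$ to a vertex of $P_i^-\cap X$, then to $r_i$, then to a vertex of $P_i^+\cap Y$, and finally to $v$.

Thus all vertices of $V\setminus S$ lie in one strong component of $G-S$. Every $r_i\notin S$ has an in-neighbour and an out-neighbour in $V\setminus S$, because $|P_i^\pm|>|S|$. So it lies in the same component. Hence $G-S$ is strongly connected, and $G$ is $k$-strong. ∎
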